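\documentclass[10pt,a4paper]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Surface diffusion of clusters:\\ long-time existence and weak--strong uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the surface diffusion flow of a cluster of finitely many regions in $\R^n$ has a weak solution for all times, for every $n\ge2$ and every initial cluster of finite perimeter. A weak solution coincides with the classical one for as long as the latter exists, also in the presence of triple junctions. For a single planar region we obtain a solution that satisfies the equation on its reduced boundary at almost every time.
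\end{abstract}

\tableofcontents

\section{Introduction}

We study the long-time evolution of a \emph{cluster} of $N\ge 2$ regions in $\R^n$, $n\ge2$, whose interfaces move by surface diffusion and may meet along triple junctions. The simplest example with a junction is the double bubble of Figure~\ref{fig}.

\begin{figure}[h]
\setlength{\unitlength}{.5mm}
\begin{center}
\begin{picture}(130,62)
\put(60,10){\circle*{2}}
\put(60,50){\circle*{2}}
\qbezier(60,10)(60,30)(60,50)
\qbezier(60,50)(25,70)(18,30)
\qbezier(18,30)(11,-18)(60,10)
\qbezier(60,50)(105,76)(108,30)
\qbezier(108,30)(110,-18)(60,10)
\put(35,27){$\Omega_1$}
\put(80,27){$\Omega_2$}
\put(118,48){$\Omega_3$}
\end{picture}
\caption{A cluster with $N=3$}\label{fig}
\end{center}
\end{figure}

The flow decreases the total area and preserves the volume of each region. Smooth solutions exist for a short time, but they need not exist for ever: interfaces can collide, necks can pinch, and a whole interface can disappear. Our aim is a solution that continues past all such events.

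For a single closed interface, short-time existence and the stability of spheres were proved in \cite{EG,EMS}, and loss of embeddedness was shown in \cite{GI}. The problem with triple junctions was derived and solved for short times in the plane by Garcke and Novick-Cohen \cite{GN}. Higher dimensions are treated in \cite{GG}; see also \cite{BP} for higher-order flows of networks. Global weak solutions are known for mean curvature flow \cite{Br,KT,HL} and for the Mullins--Sekerka flow \cite{Ch,Ro,HS}. For surface diffusion we are not aware of any unconditional existence theorem for large data, even for one region in the plane. The time discretization studied in \cite{CFJK} is known to be consistent with smooth solutions. The work closest to ours is that of Kroemer and Laux \cite{KL}. They prove a weak--strong uniqueness principle for two phases, in the case that $n=2$ or that the strong solution is stationary.

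Surface diffusion was introduced by Mullins \cite{Mu} to describe the transport of matter along the surface of a heated solid. It arises formally from Cahn--Hilliard equations with degenerate mobility \cite{CEN,GN}. Changes of topology are a basic feature of these models.

\bigskip

We now fix the setting. A \emph{cluster} is a partition of $\R^n$ into sets $\Omega_1,\dots,\Omega_N$ of finite perimeter, the \emph{phases}, with $|\Omega_i|<\infty$ for $i<N$. We write $\chi=(\chi_1,\dots,\chi_N)$ for their characteristic functions. The interface $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$ carries the unit normal $\nu_{ij}$ pointing from $\Omega_i$ into $\Omega_j$. The energy is
\[
\Per(\chi)=\sum_{i<j}\Ha^{n-1}(\Sigma_{ij})=\frac12\sum_i P(\Omega_i).
\]
On a smooth interface let $H_{ij}=\dv_\Sigma\nu_{ij}$, let $V_{ij}$ be the velocity in the direction $\nu_{ij}$, and let $\omega_{ij}$ be the outer conormal. The flow is
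\begin{equation}\label{flow}
V_{ij}=\Delta_\Sigma H_{ij}\qquad\text{on }\Sigma_{ij}.
\end{equation}
Where three phases $i,j,k$ meet, the interfaces stay attached and
\begin{equation}\label{bc}
\left\{\begin{aligned}
&\nu_{ij}+\nu_{jk}+\nu_{ki}=0,\\
&H_{ij}+H_{jk}+H_{ki}=0,\\
&\partial_{\omega_{ij}}H_{ij}=\partial_{\omega_{jk}}H_{jk}=\partial_{\omega_{ki}}H_{ki}.
\end{aligned}\right.
\end{equation}
We call smooth solutions of \eqref{flow}, \eqref{bc} \emph{regular flows}. A \emph{weak solution} $(\chi,\mu,J,\E)$ consists of clusters $\chi(t)$, oriented varifolds $\mu_{ij}(t)$, mass fluxes $J_{ij}$ and a non-increasing energy $\E(t)\ge\Per(\chi(t))$. Both notions are defined in Section~\ref{sec:2}. Our main result is the following.

\begin{teo}\label{main}
Let $n\ge2$ and $N\ge2$.

\noindent\emph{\textbf{(i) Long-time existence result:}} for every cluster $\chi^0$ and every $\delta>0$ there is a weak solution on $[0,\infty)$ with $\chi(0)=\chi^0$ and $\E(0)=\Per(\chi^0)$. It preserves the volume of each phase, and
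\begin{equation}\label{defect}
0\le\E(t)-\Per(\chi(t))\le\delta\qquad\text{for all }t\ge0 .
\end{equation}

\noindent\emph{\textbf{(ii) Uniqueness result:}} let $\chi^*$ be a regular flow on $[0,T]$. There is a constant $C$, depending only on $\chi^*$, such that every weak solution with $\chi(0)=\chi^*(0)$ satisfies
\begin{equation}\label{stab}
\sum_i\|\chi_i(t)-\chi_i^*(t)\|_{L^1}^2\le C\big(\E(0)-\Per(\chi(0))\big)\qquad\text{for all }t\in[0,T].
\end{equation}
If $\E(0)=\Per(\chi(0))$, then $\chi=\chi^*$ on $[0,T]$, and for almost every $t\le T$ the varifolds and fluxes are those of the regular flow.

\noindent\emph{\textbf{(iii) Planar result:}} if $n=N=2$, the solution in \emph{(i)} can be chosen with the following property. For almost every $t$ there are at most countably many closed unit-speed curves $\gamma_l$ of class $W^{3,2}$, of total length at most $\E(t)$ and with $\sum_l\int_{\gamma_l}(\partial_s\kappa)^2ds<\infty$, such that for all $X\in C^1_c(\R^2;\R^2)$
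\begin{equation}\label{planar}
\begin{aligned}
\int\chi_1(t)\dv X\,dx&=\sum_l\int_{\gamma_l}X\cdot\nu\,ds,\\
\int J_{12}\cdot X\,d\mu_{12}(t)&=-\sum_l\int_{\gamma_l}\partial_s\kappa\;\tau\cdot X\,ds .
\end{aligned}
\end{equation}
Here $\tau$ is the unit tangent, $\nu$ is its clockwise rotation by a right angle, and $\partial_s\nu=\kappa\tau$.
\end{teo}

In (iii) the contributions of overlapping arcs cancel, and the last sum is an integral over $\partial^*\Omega_1(t)$ alone. Thus the sets $\Omega_1(t)$ solve $V=\partial_s^2\kappa$ in the sense of distributions, and the varifold does not enter the equation.

Outside the case (iii) we obtain varifold solutions, comparable to those of \cite{Ch,HL,HS} for other flows. We do not prove that the varifolds are rectifiable, nor that $\delta=0$ is possible. No uniqueness is claimed after the first singularity. All surface tensions and mobilities are equal to one. The regular flow in (ii) may only have triple junctions, whereas no restriction is placed on the weak solution.

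Our use of tangential components resembles an idea of Dall'Acqua, Lin and Pozzi \cite{DLP}, from their long-time existence proof for elastic networks. They complete the normal velocities by tangential components, so that all curves have the same velocity at the junction. They then base their estimates on this velocity, because the junction terms paired with it add up to the balance of forces. Away from the junction the tangential components are free, and are chosen to suit the estimates.

We let all interfaces be carried by one velocity field $B$ on $\R^n$, and we use the freedom in its tangential components to arrange that
\[
B=\dv A\qquad\text{for a skew-symmetric matrix field }A .
\]
The mass flux along an interface is then $A\nu$. Consequently the relation $J=-\nabla_\Sigma H$ and the first two conditions in \eqref{bc} can be expressed by a single identity, which is linear in the varifold and does not contain $H$. No bound on the curvature is needed to pass to the limit in it. For existence we follow the gradient flow of $\Per$ in a Sobolev space of potentials $A$. For uniqueness we construct a smooth potential for the regular flow and use it as a test field.

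Several ideas are borrowed. Relative energies for multiphase flows are due to Fischer, Hensel, Laux and Simon \cite{FHLS}, and rest on the paired calibrations of \cite{LM}. They were adapted to double bubbles in \cite{HL2} and to surface diffusion in \cite{KL}. Divergence-free test fields are used for the Mullins--Sekerka flow in \cite{CL}. Flows of diffeomorphisms with Sobolev velocities go back to \cite{DGM}. In the planar case we alternate the flow with area-decreasing modifications, in the spirit of \cite{Br,KT}, and we define curvature in the presence of hidden boundaries as in \cite{Ro}.

Section~\ref{sec:2} motivates and states the definitions, and Section~\ref{sec:3} contains a compactness lemma. The fields attached to a regular flow are constructed in Sections~\ref{sec:4} and~\ref{sec:5}. The three parts of Theorem~\ref{main} are proved in Sections~\ref{sec:6}, \ref{sec:7} and~\ref{sec:8}. Two lemmas on plane curves are left to the Appendix.

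\section{Set up and notation}\label{sec:2}

We write $(\nabla B)_{ab}=\partial_bB_a$ and $(\dv A)_a=\sum_b\partial_bA_{ab}$. For quantities $f_i$ attached to the phases we put $f_{ij}=f_i-f_j$. The constants $c,C>0$ may change from line to line.

\subsection{First variation and natural boundary conditions}

Let $A$ be a skew-symmetric matrix field of class $C^2$ and let $B=\dv A$. Then
\begin{equation}\label{id1}
\dv B=0,\qquad B\cdot\nabla\phi=\dv(A^{T}\nabla\phi)\quad\text{for every smooth }\phi .
\end{equation}
On a smooth hypersurface $A\nu$ is tangential. Since $\nabla_\Sigma\nu$ is symmetric, we have
\begin{equation}\label{id2}
B\cdot\nu=-\dv_\Sigma(A\nu).
\end{equation}

Consider a cluster whose interfaces are smooth and meet in threes along a manifold $\T$ of dimension $n-2$. Near a point of $\T$ we call the three phases $1,2,3$, and the index $a=1,2,3$ stands for the pairs $23$, $31$, $12$. Integrating by parts twice and using \eqref{id2} we find
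\begin{equation}\label{firstvar}
\sum_{i<j}\int_{\Sigma_{ij}}\dv_\Sigma B
=\sum_{i<j}\int_{\Sigma_{ij}}\nabla_\Sigma H_{ij}\cdot A\nu_{ij}
+\int_{\T}\sum_a\big(B\cdot\omega_a-H_a\,\omega_a\cdot A\nu_a\big).
\end{equation}
The pairs $(\nu_a,\omega_a)$ are equally oriented orthonormal bases of the normal plane of $\T$. Hence $\omega_a\cdot A\nu_a$ does not depend on $a$. Among the fields $A$ that vanish on $\T$, the normal part of $B$ on $\T$ is arbitrary. The integral over $\T$ therefore vanishes for all $A$ if and only if $\sum_a\omega_a=0$ and $\sum_aH_a=0$. These are the first two conditions in \eqref{bc}.

\subsection{The flow}

\begin{defi}\label{def:reg}
A \emph{regular flow} on $[0,T]$ is a family of clusters $\chi^*(t)$ with open phases $\Omega_i^*(t)$, contained in a fixed ball for $i<N$. Near each point of $\R^n\times[0,T]$ we require that one of the following holds:
\begin{enumerate}
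\item only one phase is present;
\item two phases are present, separated by a smoothly moving hypersurface;
\item three different phases are present, separated by three moving hypersurfaces that have a common boundary and are smooth in space and time up to it.
\end{enumerate}
Moreover \eqref{flow} and \eqref{bc} hold. The interfaces $\Sigma^*_{ij}(t)=\partial\Omega^*_i(t)\cap\partial\Omega^*_j(t)$ are taken to be closed sets.
\end{defi}

\begin{defi}\label{def:weak}
A \emph{weak solution} consists of
\begin{itemize}
\item clusters $\chi(t)$, $t\ge0$, continuous in $t$ with respect to $L^1_{\rm loc}$;
\item for $i\ne j$, finite measures $\mu_{ij}(t)$ on $\R^n\times\mathbb S^{n-1}$, measurable in $t$, where $\mu_{ji}$ is the image of $\mu_{ij}$ under $(x,p)\mapsto(x,-p)$;
\item Borel fields $J_{ij}(t,x,p)$ orthogonal to $p$, with $J_{ji}(t,x,-p)=-J_{ij}(t,x,p)$;
\item a right-continuous function $\E\colon[0,\infty)\to[0,\infty)$.
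\end{itemize}
For almost every $t$, all $X\in C_c^1(\R^n;\R^n)$ and all skew-symmetric $A\in C_c^\infty$ we require
\begin{gather}
\int\chi_i(t)\dv X\,dx=\sum_{j\neq i}\int X\cdot p\,d\mu_{ij}(t),\qquad \sum_{i<j}|\mu_{ij}(t)|\le\E(t),\tag{W1}\label{W1}\\
\sum_{i<j}\int\big[(I-p\otimes p):\nabla\dv A+J_{ij}\cdot Ap\big]\,d\mu_{ij}(t)=0 ,\tag{W2}\label{W2}
\end{gather}
where $|\mu|$ is the total mass. For all $0\le t_1\le t_2$ and $\phi\in C_c^\infty(\R^n\times[0,\infty))$ we require
\begin{gather}
\int\chi_i\phi\,dx\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int\chi_i\,\partial_t\phi\,dx+\sum_{j\ne i}\int J_{ij}\cdot\nabla\phi\,d\mu_{ij}\Big)dt,\tag{W3}\label{W3}\\
\E(t_2)+\int_{t_1}^{t_2}\sum_{i<j}\int|J_{ij}|^2\,d\mu_{ij}\,dt\le\E(t_1).\tag{W4}\label{W4}
\end{gather}
\end{defi}

The varifolds \emph{induced} by a cluster are $\mu_{ij}=(\Ha^{n-1}\llcorner\Sigma_{ij})\otimes\delta_{\nu_{ij}}$.

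\begin{rem}\label{rem:cons}
A regular flow satisfies \eqref{W1}--\eqref{W4} with the induced varifolds, $J_{ij}=-\nabla_\Sigma H_{ij}$ and $\E=\Per$. Indeed, \eqref{W2} is \eqref{firstvar}. In \eqref{W3} and \eqref{W4} the junction terms cancel by \eqref{bc}.

Conversely, suppose that the varifolds of a weak solution are induced by a smoothly moving cluster with triple junctions. Then \eqref{W2} and \eqref{firstvar} give $J_{ij}=-\nabla_\Sigma H_{ij}$ and the first two conditions in \eqref{bc}. From \eqref{W3} one then obtains \eqref{flow} and the third condition.
\end{rem}

\section{Preliminaries}\label{sec:3}

\begin{lemma}\label{lem:basic}
For a weak solution the volumes $|\Omega_i(t)|$, $i<N$, are constant, and $\Per(\chi(t))\le\E(t)$ for every $t$.
\end{lemma}
\begin{proof}
Use $\phi(x/R)$ in \eqref{W3}, where $\phi$ is a radially non-increasing cut-off function equal to one near the origin. By \eqref{W1} and \eqref{W4} the flux term on $[0,t]$ is at most $CR^{-1}\sqrt t\,\E(0)$. Letting $R\to\infty$ gives the first claim.

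By \eqref{W1} we have $P(\Omega_i(t))\le\sum_j|\mu_{ij}(t)|$, so the second claim holds for almost every $t$. It holds for every $t$ because $\Per(\chi(\cdot))$ is lower semicontinuous and $\E$ is right-continuous.
\end{proof}

In particular, for $i<N$ we may use in \eqref{W3} functions $\phi$ that are equal to a constant outside a compact set.

\begin{lemma}[\textbf{Compactness}]\label{lem:comp}
Let $\chi^0$ be a cluster. Let $\chi^m(t)$, $t\ge0$, be clusters with induced varifolds $\mu^m$, tangential fields $J^m$ and energies $\E^m(t)\ge\Per(\chi^m(t))$. Assume that
\begin{enumerate}
\item $\chi^m(0)\to\chi^0$ in $L^1_{\rm loc}$, $\limsup_m\E^m(0)\le\Per(\chi^0)$, and \eqref{W4} holds;
\item \eqref{W3} holds up to an error of at most $\varepsilon_m\sup|\phi|$, where $\varepsilon_m\to0$;
\item for each $A$, the left-hand side of \eqref{W2} tends to zero in $L^1_{\rm loc}(dt)$.
\end{enumerate}
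Then there are a subsequence and a weak solution with $\chi(0)=\chi^0$ and $\E(0)=\Per(\chi^0)$ such that $\chi^m(t)\to\chi(t)$ in $L^1_{\rm loc}$ for every $t$, $\E^m\to\E$ almost everywhere, and
\[
\mu^m_{ij}\,dt\rightharpoonup\mu_{ij}\,dt,\qquad J^m_{ij}\mu^m_{ij}\,dt\rightharpoonup J_{ij}\mu_{ij}\,dt
\]
as Radon measures.
\end{lemma}
\begin{proof}
For $\phi\in C_c^\infty(\R^n)$ the first two assumptions give
\[
\Big|\int(\chi_i^m(t_2)-\chi_i^m(t_1))\phi\,dx\Big|\le C\sqrt{t_2-t_1}\,\sup|\nabla\phi|+\varepsilon_m\sup|\phi| .
\]
The perimeters are bounded. Hence a subsequence converges in $L^1_{\rm loc}$ at all rational times. By the estimate it converges at all times, and the limit is continuous in $t$.

By Helly's theorem we may assume that $\E^m$ converges pointwise. Let $\E$ be the right-continuous version of the limit. We may also assume that $\mu^m_{ij}\,dt$ converges. The time marginal of the limit has a bounded density, so the limit has the form $\mu_{ij}(t)\,dt$, and $\sum_{i<j}|\mu_{ij}(t)|\le\E(t)$ almost everywhere.

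The fields $J^m_{ij}$ are bounded in $L^2(\mu_{ij}^m\,dt)$. By \cite[Theorem 2.34]{AFP} a subsequence of $J^m_{ij}\mu^m_{ij}\,dt$ converges to $J_{ij}\mu_{ij}\,dt$, and the $L^2$-norm over any open time interval is lower semicontinuous. This gives \eqref{W4} at continuity points of $\E$, and then everywhere by right-continuity.

The identities in \eqref{W1}--\eqref{W3} and the relation $J\cdot p=0$ are linear in $(\chi,\mu,J\mu)$, with continuous coefficients. They pass to the limit after integration in time. A countable dense set of test fields then gives \eqref{W1} and \eqref{W2} for almost every $t$. Finally, the proof of Lemma~\ref{lem:basic} shows that the volumes are finite and that $\Per(\chi^0)\le\E(0)$. The opposite inequality holds by assumption.
\end{proof}

\section{Treatment of the triple junction}\label{sec:4}

In this section and the next we fix a regular flow $\chi^*$ on $[0,T]$, on which all constants may depend. The symbols $\nu_{ij},H_{ij},V_{ij},\T$ refer to this flow. We set
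\[
\NN_{ij}(t)=\{(x,\nu_{ij}(x,t)):x\in\Sigma_{ij}^*(t)\}
\]
and use the truncated distances
\begin{gather*}
d_i=\min\{1,\dist(x,\Omega_i^*(t))\},\qquad d_{ij}=\min\{1,\dist(x,\Sigma_{ij}^*(t))\},\\
D_{ij}=\min\{1,\dist((x,p),\NN_{ij}(t))\}.
\end{gather*}
The distance from the empty set is $+\infty$, and $d_{ij}$ is an exception to our rule on double indices. The three local models in Definition~\ref{def:reg} show that
\begin{equation}\label{dd}
d_i\le d_{ij}\le C(d_i+d_j).
\end{equation}

All fields will be built locally and glued by a finite smooth partition of unity on $\R^n\times[0,T]$. One set of the cover is the complement of a large ball. We choose the sets so that $d_{ij}\ge c$ on each of them, unless both $i$ and $j$ are present there.

\paragraph{Coordinates at the junction.}
Extend the three interfaces smoothly beyond $\T$, and let $s_a$ be the signed distances, with $\nabla s_a=\nu_a$ on $\Sigma^*_a$. The function $s_3$ vanishes on $\T=\{s_1=s_2=0\}$. Hence $s_3=-b_1s_1-b_2s_2$ with smooth $b_1,b_2$, and $b_1=b_2=1$ on $\T$ by \eqref{bc}. The functions $y_1=b_1s_1$, $y_2=b_2s_2$, $y_3=s_3$ satisfy
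\[
y_1+y_2+y_3=0,\qquad \Sigma_a^*\subset\{y_a=0\},\qquad\nabla y_a=\nu_a\ \text{ on }\T .
\]
We complete $y=(y_1,y_2)$ to coordinates $(y,z)$, $z\in\R^{n-2}$, depending smoothly on $t$.

A smooth function that vanishes on $\T$ has the form $y_1f_1+y_2f_2$ with smooth $f_1,f_2$. If its gradient vanishes there as well, it has the form $\sum_ay_a^2f_a$, because $2y_1y_2=y_3^2-y_1^2-y_2^2$.

\begin{lemma}\label{lem:xi}
There are smooth vector fields $\xi_i$ and smooth functions $\vartheta_i$ on $\R^n\times[0,T]$ such that, for $i\neq j$,
\begin{gather}
\xi_{ij}=\nu_{ij},\qquad\dv\xi_{ij}=H_{ij},\qquad\vartheta_{ij}=0\qquad\text{on }\Sigma_{ij}^*,\label{xi}\\
\vartheta_{ij}\ge c\,d_i\qquad\text{on }\Omega_j^* .\label{theta}
\end{gather}
Outside a ball we have $\xi_i=0$, $\vartheta_N=0$, and $\vartheta_i=1$ for $i<N$.
\end{lemma}
\begin{proof}
These conditions survive gluing. For the divergence this is so because the gradients of the cut-off functions add up to zero.

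In each local model we put $\xi_l=0$ and $\vartheta_l=1$ for the absent phases. If only $j$ is present, take $\xi_j=0$ and $\vartheta_j=0$. If $i$ and $j$ are present and $s$ is the signed distance to their interface, take $\xi_i=-\xi_j=\frac12\nabla s$ and $\vartheta_i=-\vartheta_j=\frac12s$.

At a junction it is enough to prescribe three differences with sum zero, since one can then put $f_i=\frac13(f_{ij}+f_{ik})$. For $\vartheta$ we take the differences $y_a$. The phase $\Omega_j^*$ is the sector on which $\vartheta_{ij}>0$ and $\vartheta_{kj}>0$. Its opening is less than $\pi$, so \eqref{theta} holds in a small neighbourhood.

For $\xi$ we start from the fields $\nabla s_a$, which satisfy \eqref{xi}. Their sum $S$ need not be zero, but \eqref{bc} gives $S=0$ and $\dv S=0$ on $\T$. We claim that
\begin{equation}\label{split}
S=\sum_ay_aW_a\qquad\text{with }W_a\text{ smooth and tangent to }\{y_a=0\}.
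\end{equation}
Then $y_aW_a$ and its divergence vanish on $\Sigma_a^*$, and the differences $\nabla s_a-y_aW_a$ have all the required properties.

To prove \eqref{split}, write $S$ in the coordinates $(y,z)$. Its $z$-part vanishes on $\T$, so it has the required form. Its $y$-part is $L(z,t)y+O(|y|^2)$, and the remainder has the form $\sum_ay_a^2\tilde W_a$. The $2\times2$ matrix $L$ has trace $\dv S|_{\T}=0$. The linear fields
\[
y_1\partial_{y_2},\qquad y_2\partial_{y_1},\qquad y_3(\partial_{y_1}-\partial_{y_2})
\]
form a basis of the trace-free ones, and each of them has the required form.
\end{proof}

By \eqref{xi} we have $\nu_{ij}\cdot\partial_{\nu_{ij}}\xi_{ij}=\dv\xi_{ij}-H_{ij}=0$ on $\Sigma_{ij}^*$. Since $|\xi_{ij}|=1$ there, it follows that
\begin{equation}\label{xi2}
(\nabla\xi_{ij})^T\nu_{ij}=0\quad\text{on }\Sigma_{ij}^*,\qquad\text{and hence}\qquad|\xi_{ij}|^2\le1+Cd_{ij}^2 .
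\end{equation}

For a weak solution and a constant $M>0$ we define the \emph{relative energy}
\begin{equation}\label{rel}
\Rel(t)=\E(t)-\sum_i\int\chi_i\dv\xi_i\,dx+M\sum_i\int(\chi_i-\chi_i^*)\vartheta_i\,dx ,
\end{equation}
and we put $\mathcal F(t)=\sum_i\int\chi_id_i\,dx$. For any functions $f_i$ we have the pointwise identity
\[
\sum_i(\chi_i-\chi_i^*)f_i=\sum_{i\ne j}\chi_i\chi_j^*f_{ij}.
\]
By \eqref{theta}, the last sum in \eqref{rel} is therefore at least $c\mathcal F$. By \eqref{dd}, also
\begin{equation}\label{bulk}
\Big|\int\sum_i(\chi_i-\chi_i^*)f_i\,dx\Big|\le C\mathcal F\qquad\text{whenever }|f_{ij}|\le Cd_{ij}\text{ for all }i\ne j .
\end{equation}

The smooth fields $\xi_{ij}$ may be longer than one, so it is not obvious that $\Rel\ge0$. We repair this with a Lipschitz correction, which will never be differentiated in time.

\begin{lemma}[\textbf{Coercivity}]\label{lem:coer}
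If $M$ is large enough, then every weak solution satisfies, for almost every $t\in[0,T]$,
\[
\Rel(t)\ge\Big(\E(t)-\sum_{i<j}|\mu_{ij}(t)|\Big)+c\sum_{i<j}\int D_{ij}^2\,d\mu_{ij}(t)+\mathcal F(t).
\]
\end{lemma}
\begin{proof}
We first construct compactly supported fields $\tilde\xi_i$, Lipschitz in $x$ uniformly in $t$, such that $\eta_i=\tilde\xi_i-\xi_i$ satisfies
\begin{equation}\label{tilde}
|\tilde\xi_{ij}|\le1-c\,d_{ij}^2,\qquad|\eta_{ij}|\le Cd_{ij}^2,\qquad|\nabla\eta_{ij}|\le Cd_{ij}.
\end{equation}
These conditions survive gluing. Where only one phase is present we take $\tilde\xi_i=0$ for all $i$.

At a point where two or three phases meet, let $\zeta_i$ be the constant unit vector pointing into the present phase $\Omega_i^*$: the inner normal in the first case, the bisector of the sector in the second. Near the point we have $\zeta_i\cdot\xi_{ij}\le-\frac12$ and $\zeta_j\cdot\xi_{ij}\ge\frac12$. For the present phases put
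\[
\tilde\xi_i=\xi_i+Kd_i^2\,\zeta_i .
\]
By \eqref{xi2} and \eqref{dd},
\[
|\tilde\xi_{ij}|^2\le1+Cd_{ij}^2-K(d_i^2+d_j^2)+CK^2d_{ij}^4 .
\]
Choose first $K$ large and then the neighbourhood small. Then \eqref{tilde} holds for the present pairs. For an absent phase $l$ let $\tilde\xi_l$ be the mean of the present $\tilde\xi_i$. Then $|\tilde\xi_{il}|\le\frac23$ for all $i$, and \eqref{tilde} follows because $d_{il}\ge c$.

By mollification, \eqref{W1} holds for Lipschitz fields. Therefore
\begin{align*}
\E-\sum_i\int\chi_i\dv\xi_i\,dx
={}&\Big(\E-\sum_{i<j}|\mu_{ij}|\Big)+\sum_{i<j}\int(1-\tilde\xi_{ij}\cdot p)\,d\mu_{ij}\\
&+\sum_i\int\chi_i\dv\eta_i\,dx .
\end{align*}
Since $\tilde\xi_{ij}$ is Lipschitz and equals $\nu_{ij}$ on $\Sigma^*_{ij}$, we have
\[
1-\tilde\xi_{ij}\cdot p=\tfrac12|p-\tilde\xi_{ij}|^2+\tfrac12(1-|\tilde\xi_{ij}|^2)\ge c\,D_{ij}^2 .
\]
Moreover $\sum_i\int\chi_i^*\dv\eta_i\,dx=0$, because $\eta_{ij}=0$ on $\Sigma^*_{ij}$. By \eqref{bulk} the last sum in the identity above is at least $-C\mathcal F$. This is compensated by the last term in \eqref{rel} if $M$ is large.
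\end{proof}

We keep this value of $M$ from now on.

\section{Treatment of the tangential component}\label{sec:5}

Equation \eqref{flow} prescribes only normal velocities. We now add tangential components in such a way that the total velocity has a smooth potential across the junction. As in \cite[Section~5]{DLP}, we use that the three interfaces share one velocity $v$ on $\T$. Thus $V_a=v\cdot\nu_a$, and
\begin{equation}\label{sumV}
V_1+V_2+V_3=0\qquad\text{on }\T .
\end{equation}
Write $J_{ij}^*=-\nabla_\Sigma H_{ij}$, so that $V_{ij}=-\dv_\Sigma J^*_{ij}$.

\begin{lemma}[\textbf{Potential of the velocity}]\label{lem:A}
There is a smooth, compactly supported, skew-symmetric field $A$ on $\R^n\times[0,T]$ with
\begin{equation}\label{Anu}
A\nu_{ij}=J_{ij}^*\qquad\text{on }\Sigma_{ij}^*\text{ for all }i\ne j.
\end{equation}
The flow of $B=\dv A$ carries each $\Omega_i^*(t)$ and each $\Sigma_{ij}^*(t)$ along with the regular flow.
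\end{lemma}
\begin{proof}
Condition \eqref{Anu} survives gluing. Away from the interfaces we take $A=0$. Near a point of one interface we take a smooth skew-symmetric extension of $J^*\otimes\nu-\nu\otimes J^*$. It remains to treat a point of $\T$.

We first observe that \eqref{Anu} can be solved at each point of $\T$. By the last condition in \eqref{bc} we have $J_a^*=f\omega_a+J_a^\top$, where $f$ does not depend on $a$ and $J_a^\top$ is tangent to $\T$. Differentiating $\sum_aH_a=0$ along $\T$ gives $\sum_aJ_a^\top=0$. Hence $\nu_a\mapsto J_a^*$ defines a linear map on the normal plane of $\T$. Its component in that plane is $f$ times a rotation by a right angle. It therefore extends to a skew-symmetric matrix.

Now we describe $A$ by its components
\[
u=\nabla y_1\cdot A\nabla y_2,\qquad v_a^l=\nabla z_l\cdot A\nabla y_a ,
\]
and we set $\nabla z_l\cdot A\nabla z_{l'}=0$. The only constraint on the components is $\sum_av_a^l=0$. Condition \eqref{Anu} on $\Sigma_a^*$ reads $A\nabla y_a=|\nabla y_a|J_a^*$, and both sides are orthogonal to $\nabla y_a$. So it says that $u$ and $v_a^l$ take prescribed smooth values $u_a$ and $w_a^l$ on $\Sigma_a^*$. By the previous paragraph,
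\[
u_1=u_2=u_3\quad\text{and}\quad\sum_aw_a^l=0\qquad\text{on }\T .
\]

Extend the $w_a^l$ smoothly and write $\sum_aw_a^l=y_1f_1^l+y_2f_2^l$. Put
\[
v_1^l=w_1^l-y_1f_1^l,\qquad v_2^l=w_2^l-y_2f_2^l,\qquad v_3^l=w_3^l .
\]
Extend $u_1$ and $u_2$ smoothly to $\{y_1=0\}$ and $\{y_2=0\}$, and take at first
\[
u=u_1(y_2,z)+u_2(y_1,z)-u_1(0,z).
\]
The resulting field satisfies \eqref{Anu} on $\Sigma_1^*$ and $\Sigma_2^*$. On $\Sigma_3^*$ the error is
\[
A\nu_3-J_3^*=\varrho\,(\partial_{y_1}-\partial_{y_2}),
\]
where $\varrho$ is $u-u_3$ times a smooth non-vanishing factor. In particular $\varrho=0$ on $\T$. By \eqref{id2} and \eqref{sumV}, on $\T$ we have
\[
\dv_\Sigma(A\nu_3-J_3^*)=\sum_a\dv_\Sigma(A\nu_a-J_a^*)=-\dv A\cdot\sum_a\nu_a+\sum_aV_a=0 .
\]
Hence $(\partial_{y_1}-\partial_{y_2})\varrho=0$ on $\T$, and $u-u_3$ vanishes to second order at the boundary of $\Sigma_3^*$. Since $y_1y_2=-y_1^2$ on $\Sigma_3^*$, we can write $u-u_3=y_1y_2f_0$ there, with $f_0$ smooth near the point. Replacing $u$ by $u-y_1y_2f_0$ removes the error and changes nothing on $\Sigma_1^*$ and $\Sigma_2^*$. This proves \eqref{Anu}.

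By \eqref{id2} and \eqref{Anu} we have $B\cdot\nu_{ij}=V_{ij}$ on $\Sigma_{ij}^*$. So $\partial_t+B\cdot\nabla$ is tangent to each interface in space-time, and hence to the junctions. The last claim follows.
\end{proof}

We write $D_t=\partial_t+B\cdot\nabla$ and $g_i=\dv\xi_i-M\vartheta_i$, and we define
\begin{align*}
G_{ij}(x,p,t)&=Ap+(I-p\otimes p)\nabla g_{ij},\\
Q_{ij}(x,p,t)&=(I-p\otimes p):\nabla B-\big(D_t\xi_{ij}-(\xi_{ij}\cdot\nabla)B\big)\cdot p .
\end{align*}

\begin{lemma}\label{lem:quad}
We have $|G_{ij}|\le CD_{ij}$, $|Q_{ij}|\le CD_{ij}^2$ and $|D_t\vartheta_{ij}|\le Cd_{ij}$.
\end{lemma}
\begin{proof}
All three quantities are smooth, with bounded derivatives. Since $g_{ij}=H_{ij}$ on $\Sigma_{ij}^*$, equation \eqref{Anu} gives $G_{ij}=0$ on $\NN_{ij}$. The function $\vartheta_{ij}$ vanishes on $\Sigma_{ij}^*$, which is transported by $B$, so $D_t\vartheta_{ij}$ vanishes there too. This proves the first and the third estimate.

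For $q\in\R^n\setminus\{0\}$ let $e(x,q,t)=|q|-\xi_{ij}(x,t)\cdot q$. By \eqref{xi} and \eqref{xi2}, the function $e$ and its gradient in $(x,q)$ vanish on the cone
\[
\{(x,\lambda\nu_{ij}(x,t)):x\in\Sigma_{ij}^*(t),\ \lambda>0\}.
\]
By Lemma~\ref{lem:A}, these cones are transported by the flow of
\[
\dot x=B,\qquad\dot q=-(\nabla B)^Tq .
\]
Compose $e$ with this flow from time $t$ to time $t'$. For every $t'$ the result vanishes, together with its gradient, on the cone at time $t$. The same is then true of its derivative with respect to $t'$. At $t'=t$ and $q=p\in\mathbb S^{n-1}$ this derivative is
\[
-p\cdot(\nabla B)p-D_t\xi_{ij}\cdot p+p\cdot(\xi_{ij}\cdot\nabla)B .
\]
This equals $Q_{ij}$, because $\dv B=0$. Taylor's formula at a nearest point of $\NN_{ij}(t)$ gives the second estimate.
\end{proof}

\section{Long-time existence result}\label{sec:6}

\begin{proof}[Proof of Theorem~\ref{main} \emph{(i)}]
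Fix an integer $r>n/2+3$. Let $\mathbb H$ be the Hilbert space of skew-symmetric fields of class $W^{r,2}(\R^n)$. It embeds into the space $C^3_b$ of fields with bounded continuous derivatives up to order three.

\bigskip
\noindent\textbf{First Step:} \underline{A regularized flow.}
\smallskip

Let $h>0$. Given a cluster, we determine $A\in\mathbb H$ by requiring that, for all $A'\in\mathbb H$,
\begin{equation}\label{scheme}
h\langle A,A'\rangle_{\mathbb H}+\sum_{i<j}\int_{\Sigma_{ij}}\big[A\nu_{ij}\cdot A'\nu_{ij}+\dv_\Sigma(\dv A')\big]\,d\Ha^{n-1}=0 .
\end{equation}
By the Lax--Milgram theorem there is exactly one such $A$, and $\|A\|_{\mathbb H}\le C\Per(\chi)/h$. We want to move the cluster with velocity $\dv A$.

We look for the cluster as the image of $\chi^0$ under a map $\Phi$. Let $\mathcal U$ be the set of maps $\Phi\in\mathrm{id}+C^1_b(\R^n;\R^n)$ with $\inf\det\nabla\Phi>0$. On the initial interface $\Sigma^0_{ij}$ put $q=(\operatorname{cof}\nabla\Phi)\nu_{ij}^0$ and $\hat q=q/|q|$. If $\Phi$ is a diffeomorphism, the area formula shows that the integral in \eqref{scheme} equals
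\[
\int_{\Sigma^0_{ij}}\big[A(\Phi)\hat q\cdot A'(\Phi)\hat q+(I-\hat q\otimes\hat q):(\nabla\dv A')(\Phi)\big]\,|q|\,d\Ha^{n-1}.
\]
We use this expression to define $A[\Phi]$ for every $\Phi\in\mathcal U$.

The bilinear and the linear form occurring here depend on $\Phi$ in a locally Lipschitz way, in the operator norm, because $\mathbb H\subset C_b^3$. Hence so do $A[\Phi]\in\mathbb H$ and $(\dv A[\Phi])\circ\Phi\in C^1_b$. By the Picard--Lindel\"of theorem the problem
\[
\partial_t\Phi=(\dv A[\Phi])\circ\Phi,\qquad\Phi(0)=\mathrm{id},
\]
has a unique maximal solution in $\mathcal U$. It is the flow of the divergence-free field $B(t)=\dv A[\Phi(t)]$, so each $\Phi(t)$ is a volume-preserving diffeomorphism.

Let $\chi^h(t)=\chi^0\circ\Phi(t)^{-1}$ and $A^h(t)=A[\Phi(t)]$. The first variation formula and \eqref{scheme} with $A'=A^h$ give
\begin{equation}\label{energyh}
\frac{d}{dt}\Per(\chi^h)=-h\|A^h\|_{\mathbb H}^2-\sum_{i<j}\int_{\Sigma_{ij}}|A^h\nu_{ij}|^2\,d\Ha^{n-1}.
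\end{equation}
Thus $\|B(t)\|_{C^2_b}\le C\Per(\chi^0)/h$. If the maximal time were finite, $\nabla\Phi$ would stay bounded up to it. Then $\Phi(t)$ would converge in $\mathrm{id}+C^1_b$ to a map with determinant one, and the solution could be continued. So it exists for all times.

\bigskip
\noindent\textbf{Second Step:} \underline{Passage to the limit.}
\smallskip

Let $\mu^h$ be the induced varifolds, and put $J^h_{ij}=A^hp$ and $\E^h=\Per(\chi^h)$. Then \eqref{W4} follows from \eqref{energyh}. By \eqref{id1},
\[
\frac{d}{dt}\int\chi_i^h\phi\,dx=\int\chi_i^h\big(\partial_t\phi+B\cdot\nabla\phi\big)dx
=\int\chi_i^h\partial_t\phi\,dx+\sum_{j\ne i}\int\nabla\phi\cdot A^hp\,d\mu^h_{ij},
\]
which is \eqref{W3}.

By \eqref{scheme}, the left-hand side of \eqref{W2} for a test field $A'$ equals $-h\langle A^h,A'\rangle_{\mathbb H}$. By \eqref{energyh} its norm in $L^2(0,\infty)$ is at most $\sqrt{h\Per(\chi^0)}\,\|A'\|_{\mathbb H}$. Lemma~\ref{lem:comp}, applied to a sequence $h\to0$, gives a weak solution with $\chi(0)=\chi^0$ and $\E(0)=\Per(\chi^0)$. It preserves the volumes by Lemma~\ref{lem:basic}.

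\bigskip
\noindent\textbf{Third Step:} \underline{Proof of \eqref{defect}.}
\smallskip

Suppose that $\E(t)-\Per(\chi(t))>\delta$ for some $t$, and let $t_1$ be the infimum of such times. Since $\E$ is right-continuous and $\Per(\chi(\cdot))$ is lower semicontinuous, we have $\E(t_1)-\Per(\chi(t_1))\ge\delta$. In particular $t_1>0$.

On $[t_1,\infty)$ we replace the solution by one given by the second step, with initial cluster $\chi(t_1)$ and initial energy $\Per(\chi(t_1))$. The result is again a weak solution, since the energy only jumps downwards. We repeat the procedure from $t_1$. Each restart lowers the energy by at least $\delta$, so there are at most $\Per(\chi^0)/\delta$ of them. The final solution satisfies \eqref{defect}.
\end{proof}

\section{Uniqueness result}\label{sec:7}

\begin{proof}[Proof of Theorem~\ref{main} \emph{(ii)}]
We use the fields of Sections~\ref{sec:4} and~\ref{sec:5}. The first step applies to any weak solution, whatever its initial value.

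\bigskip
\noindent\textbf{First Step:} \underline{Evolution of the relative energy.}
\smallskip

We have
\[
\Rel=\E-\sum_i\int\chi_ig_i\,dx-M\sum_i\int\chi_i^*\vartheta_i\,dx .
\]
By \eqref{id1} and \eqref{W1},
\[
\int\chi_i\,B\cdot\nabla g_i\,dx=\sum_{j\ne i}\int Ap\cdot\nabla g_i\,d\mu_{ij}.
\]
Hence \eqref{W3} gives, for almost every $t$,
\[
\frac{d}{dt}\sum_i\int\chi_ig_i\,dx=\sum_i\int\chi_iD_tg_i\,dx+\sum_{i<j}\int(J_{ij}-Ap)\cdot\nabla g_{ij}\,d\mu_{ij},
\]
and the function that is differentiated here is absolutely continuous. By Lemma~\ref{lem:A},
\[
\frac{d}{dt}\int\chi_i^*\vartheta_i\,dx=\int\chi_i^*D_t\vartheta_i\,dx .
\]
Since $\dv B=0$, we have $D_t\dv\xi_i=\dv\big(D_t\xi_i-(\xi_i\cdot\nabla)B\big)$. So \eqref{W1} gives
\[
\sum_i\int\chi_i\,D_t\dv\xi_i\,dx=\sum_{i<j}\int\big(D_t\xi_{ij}-(\xi_{ij}\cdot\nabla)B\big)\cdot p\,d\mu_{ij}.
\]
We combine these identities with \eqref{W4}, and we add \eqref{W2} for the potential $A(t)$ of the regular flow. The result is
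\begin{align*}
\Rel(t)-\Rel(0)\le{}&\int_0^t\sum_{i<j}\int\big[-(J_{ij}-Ap)\cdot(J_{ij}+\nabla g_{ij})+Q_{ij}\big]\,d\mu_{ij}\,dt'\\
&+M\int_0^t\!\!\int\sum_i(\chi_i-\chi_i^*)D_t\vartheta_i\,dx\,dt' .
\end{align*}
The vector $J_{ij}-Ap$ is orthogonal to $p$. Therefore
\begin{align*}
-(J_{ij}-Ap)\cdot(J_{ij}+\nabla g_{ij})&=-|J_{ij}-Ap|^2-(J_{ij}-Ap)\cdot G_{ij}\\
&\le-\tfrac12|J_{ij}-Ap|^2+\tfrac12|G_{ij}|^2 .
\end{align*}
By Lemma~\ref{lem:quad}, \eqref{bulk} and Lemma~\ref{lem:coer}, the terms containing $G_{ij}$, $Q_{ij}$ and $D_t\vartheta_i$ are bounded by $C\int_0^t\Rel\,dt'$. The function $\Rel$ is bounded and right-continuous, and it is non-negative by Lemma~\ref{lem:coer}. Gronwall's lemma yields
\begin{equation}\label{gronwall}
\Rel(t)+\frac12\int_0^t\sum_{i<j}\int|J_{ij}-Ap|^2\,d\mu_{ij}\,dt'\le e^{Ct}\,\Rel(0)\qquad\text{for }t\in[0,T].
\end{equation}

\bigskip
\noindent\textbf{Second Step:} \underline{Conclusion.}
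\smallskip

If $\chi(0)=\chi^*(0)$, then $\Rel(0)=\E(0)-\Per(\chi(0))$ by \eqref{xi}. For $0<\rho\le\frac12$ the set $\{0<d_i\le\rho\}$ has measure at most $C\rho$. Hence
\[
\sum_i\|\chi_i-\chi_i^*\|_{L^1}=2\sum_i|\Omega_i\setminus\Omega_i^*|\le C\rho+2\mathcal F/\rho .
\]
The left-hand side is also bounded in terms of the conserved volumes. Optimizing in $\rho$ we find that its square is at most $C\mathcal F$. Now Lemma~\ref{lem:coer} and \eqref{gronwall} give \eqref{stab} for almost every $t$, and by continuity for every $t$.

Finally let $\Rel(0)=0$. Then $\chi=\chi^*$, and for almost every $t$ the measure $\mu_{ij}(t)$ is concentrated on $\NN_{ij}(t)$. Let $m_{ij}$ be its projection to $\R^n$. Then \eqref{W1} reads
\[
\sum_{j\ne i}\nu_{ij}\big(m_{ij}-\Ha^{n-1}\llcorner\Sigma_{ij}^*\big)=0 .
\]
Off the junctions the interfaces are disjoint. On a junction the two normals of a phase are linearly independent. Hence $m_{ij}=\Ha^{n-1}\llcorner\Sigma_{ij}^*$. By \eqref{gronwall} and \eqref{Anu}, also $J_{ij}=A\nu_{ij}=-\nabla_\Sigma H_{ij}$.
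\end{proof}

\section{The planar case}\label{sec:8}

\begin{proof}[Proof of Theorem~\ref{main} \emph{(iii)}]
Here $n=N=2$ and we write $\Omega=\Omega_1$. It suffices to construct, from every initial set, a weak solution with $\E(0)=P(\Omega^0)$ and the stated property. The finitely many restarts that give \eqref{defect} preserve this property.

\bigskip
\noindent\textbf{First Step:} \underline{Approximation by smooth embedded flows.}
\smallskip

Fix an integer $m\ge1$. Let $t_m>0$ be the time given by Lemma~\ref{lem:life} for $\Lambda=m$, $L_0=P(\Omega^0)+2$ and the radius $r_\Lambda$ of Lemma~\ref{lem:filter}. We define $\Omega^m(t)$ successively on the intervals $[lt_m,(l+1)t_m)$, $l=0,1,\dots$

At time $lt_m$ we replace the current set by the smooth set of Lemma~\ref{lem:filter}, with $\Lambda=m$ and $\varepsilon=2^{-l}/m$. For $l=0$ the current set is $\Omega^0$. We then let its boundary move by \eqref{flow} for the time $t_m$. On the $l$-th interval we put
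\[
\E^m(t)=P(\Omega^m(t))+2^{-l}/m,\qquad J^m_{12}=-\partial_s\kappa\,\tau .
\]
By \eqref{filter} and Remark~\ref{rem:cons}, inequality \eqref{W4} holds and $\E^m(0)\le P(\Omega^0)+2/m$. In particular the bound $L_0$ on the length is never exceeded.

Summing \eqref{filter} over $l$ shows that all the replacements together change the set by an area of at most $L_0/m$. So \eqref{W3} holds up to an error of at most $L_0m^{-1}\sup|\phi|$. Identity \eqref{W2} holds exactly. Lemma~\ref{lem:comp} gives a weak solution as the limit of a subsequence, which we do not relabel.

\bigskip
\noindent\textbf{Second Step:} \underline{Times of bounded dissipation.}
\smallskip

Let $Z_m(t)=\int_{\partial\Omega^m(t)}(\partial_s\kappa)^2ds$, so that $\int_0^\infty Z_m\,dt\le L_0$. By Fatou's lemma $\liminf_mZ_m(t)<\infty$ for almost every $t$. Fix such a time, at which also $\E^m(t)\to\E(t)$, and take any subsequence along which $Z_m(t)$ is bounded.

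Let $\gamma$ be a boundary curve of length $\ell$, and put $Z_\gamma=\int_\gamma(\partial_s\kappa)^2ds$. As $\gamma$ is simple, the mean $\bar\kappa$ of its curvature is $\pm2\pi/\ell$. Hence
\begin{equation}\label{large}
|\kappa|\le2\pi/\ell+\sqrt{\ell Z_\gamma}.
\end{equation}
Since $\int_\gamma\nu\,ds=\int_\gamma\kappa\nu\,ds=0$, we also have
\[
\Big|\int_\gamma\partial_s\kappa\,\tau\,ds\Big|=\Big|\int_\gamma\kappa^2\nu\,ds\Big|=\Big|\int_\gamma(\kappa-\bar\kappa)^2\nu\,ds\Big|\le\ell^2Z_\gamma .
\]
Subtracting from $X\in C_c^1$ its value at one point of $\gamma$, we obtain
\begin{equation}\label{small}
\Big|\int_\gamma X\cdot\nu\,ds\Big|\le C_X\ell^2,\qquad
\Big|\int_\gamma\partial_s\kappa\,\tau\cdot X\,ds\Big|\le C_X\big(\ell^2Z_\gamma+\ell\sqrt{\ell Z_\gamma}\big).
\end{equation}
Thus the curves shorter than $\ell_0$ contribute at most $C\ell_0$ to both integrals, uniformly along the subsequence.

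Order the curves by decreasing length. By \eqref{large} we can pass to a further subsequence so that, for each $l$, one of the following holds: the $l$-th curve converges in $C^2$ and weakly in $W^{3,2}$, its length tends to zero, or it leaves every compact set. Let $\gamma_l$ be the limits in the first case. Their total length is at most $\E(t)$, and $\sum_lZ_{\gamma_l}<\infty$. By \eqref{small}, the first identity in \eqref{planar} holds, and along this subsequence
\begin{equation}\label{fm}
f_m(t):=\int J^m_{12}\cdot X\,d\mu^m_{12}(t)\ \longrightarrow\ -\sum_l\int_{\gamma_l}\partial_s\kappa\,\tau\cdot X\,ds .
\end{equation}

We claim that the limit depends only on $\Omega(t)$ and $X$. If two $W^{3,2}$ graphs agree on a set, their derivatives up to order three agree almost everywhere on it. Moreover the vector $\partial_s\kappa\,\tau$ changes sign when the orientation is reversed. So at almost every common point of two curves, the pairs $(\nu,\partial_s\kappa\,\tau)$ are equal or opposite.

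By the first identity in \eqref{planar}, the normals of the curves through a point add up to the outer normal of $\Omega(t)$ almost everywhere on $\partial^*\Omega(t)$, and to zero almost everywhere else. The sum in \eqref{fm} therefore equals
\[
\int_{\partial^*\Omega(t)}\partial_s\kappa\,\tau\cdot X\,d\Ha^1 ,
\]
where $\partial_s\kappa\,\tau$ is computed on any curve through the point, oriented as $\partial^*\Omega(t)$. This proves the claim. We call the limit in \eqref{fm} $f(t)$.

\bigskip
\noindent\textbf{Third Step:} \underline{Identification of the flux.}
\smallskip

For almost every $t$ we have shown that $f_m(t)\to f(t)$ along every subsequence on which $Z_m(t)$ is bounded. In particular $f$ is measurable. Since $|f_m|\le C\sqrt{Z_m}$, we have $|f|^2\le C\liminf_mZ_m$, and $f\in L^2(0,\infty)$.

Fix $T$ and $K$. By dominated convergence, the integral of $|f_m-f|$ over $[0,T]\cap\{Z_m\le K\}$ tends to zero. The set $\{Z_m>K\}$ has measure at most $L_0/K$. By the Cauchy--Schwarz inequality the integral over that set is at most $C/\sqrt K$. Hence $f_m\to f$ in $L^1(0,T)$.

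On the other hand $f_m$ converges to $\int J_{12}\cdot X\,d\mu_{12}(t)$ in the sense of distributions, by Lemma~\ref{lem:comp}. Using a countable dense set of fields $X$, we obtain the second identity in \eqref{planar} for almost every $t$.
\end{proof}

\appendix

\section{Supporting lemmas}

A finite union of closed curves is called \emph{$r$-separated} if any two of its points at distance less than $r$ lie on the same curve and are joined by an arc at most twice as long as their distance. Coinciding points with different parameters are not allowed.

\begin{lemma}\label{lem:filter}
For every $\Lambda\ge1$ there is $r_\Lambda>0$ with the following property. Let $\Omega\subset\R^2$ have finite area and perimeter, and let $\varepsilon>0$. Then there is a bounded set $\Omega'$, whose boundary is a smooth $r_\Lambda$-separated finite union of curves with $|\kappa|\le2\Lambda$, such that
\begin{equation}\label{filter}
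P(\Omega')+\Lambda|\Omega'\triangle\Omega|\le P(\Omega)+\varepsilon .
\end{equation}
\end{lemma}
\begin{proof}
By the direct method there is a minimizer $F$ of $P(F)+\Lambda|F\triangle\Omega|$. It satisfies \eqref{filter} with $\varepsilon=0$, and
\[
P(F)\le P(F')+\Lambda|F\triangle F'|\qquad\text{for all sets }F' .
\]
We use the regularity theory for such $\Lambda$-minimizers, see \cite[Part~III]{Ma}. In the plane their boundaries are embedded $C^{1,1}$ curves with $|\kappa|\le\Lambda$. Moreover, there is a radius depending only on $\Lambda$ such that, in each disc of that radius centred on $\partial F$, the boundary lies on a single graph of slope at most one. The uniformity of the radius follows from the compactness of $\Lambda$-minimizers, the small-excess regularity theorem, and the fact that the only non-trivial perimeter minimizers in $\R^2$ are half-planes.

Each boundary curve has length at least $2\pi/\Lambda$. So there are finitely many, and $F$ is bounded. We mollify their arc-length parametrizations at a small scale. The new curves converge to the old ones in $C^1$, and their second derivatives are bounded by $\Lambda$. They bound a set $\Omega'$ with the stated properties.
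\end{proof}

\begin{lemma}\label{lem:life}
Given $\Lambda,L_0,r>0$ there is $t_*>0$ with the following property. If a smooth $r$-separated union of closed curves has length at most $L_0$ and $|\kappa|\le2\Lambda$, then its evolution by $V=\partial_s^2\kappa$ is smooth and embedded on $[0,t_*]$.
\end{lemma}
\begin{proof}
All constants depend only on $\Lambda,L_0,r$. Each curve has a smooth evolution, which can be continued as long as $\int\kappa^2ds$ is bounded \cite[Theorem~3.1]{DKS}. Its length $\ell$ decreases, and $\ell\int\kappa^2ds\ge4\pi^2$. The Gagliardo--Nirenberg inequality (see \cite{DKS} or \cite[Section~3.1]{DLP}) gives
\[
\frac{d}{dt}\int\kappa^2ds=-2\int(\partial_s^2\kappa)^2ds-\int\kappa^3\,\partial_s^2\kappa\,ds\le-\int V^2ds+C\Big(\int\kappa^2ds\Big)^5 .
\]
Initially $\int\kappa^2ds\le4\Lambda^2L_0$. So on a uniform time interval the solution exists, and $\int\kappa^2ds$, $1/\ell$ and $\iint V^2ds\,dt$ are bounded.

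Parametrize the curve with constant speed over $\R/\mathbb Z$, with a tangential velocity $\varphi$ of mean zero. Then $\partial_s\varphi+\kappa V$ is constant along the curve, and hence
\[
|\varphi|\le2\int|\kappa V|\,ds\le C\|V\|_{L^2}.
\]
It follows that $\|\gamma(t)-\gamma(0)\|_{L^2}\le Ct^{1/2}$. Interpolation with the bound in $W^{2,2}$ gives $\|\gamma(t)-\gamma(0)\|_{C^1}\le Ct^{1/8}$. Since the initial curves are $r$-separated, they remain embedded and disjoint for a uniform time.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems.} Oxford University Press, 2000.

\bibitem{BP} L.~Benatti, A.~Pluda. One thousand and one higher-order geometric flows of networks. arXiv:2607.13894.

\bibitem{Br} K.~A.~Brakke. \emph{The Motion of a Surface by Its Mean Curvature.} Princeton University Press, 1978.

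\bibitem{CEN} J.~W.~Cahn, C.~M.~Elliott, A.~Novick-Cohen. The Cahn--Hilliard equation with a concentration dependent mobility: motion by minus the Laplacian of the mean curvature. \emph{European J. Appl. Math.} 7 (1996).

\bibitem{CL} A.~Chambolle, T.~Laux. Mullins--Sekerka as the Wasserstein flow of the perimeter. \emph{Proc. Amer. Math. Soc.} 149 (2021).

\bibitem{Ch} X.~Chen. Global asymptotic limit of solutions of the Cahn--Hilliard equation. \emph{J. Differential Geom.} 44 (1996).

\bibitem{CFJK} M.~Cicalese, N.~Fusco, V.~Julin, A.~Kubin. Consistency for the surface diffusion flat flow in three dimensions. Preprint, 2025.

\bibitem{DLP} A.~Dall'Acqua, C.-C.~Lin, P.~Pozzi. Flow of elastic networks: long-time existence result. arXiv preprint, December 2018; \emph{Geom. Flows} 4 (2019).

\bibitem{DGM} P.~Dupuis, U.~Grenander, M.~I.~Miller. Variational problems on flows of diffeomorphisms for image matching. \emph{Quart. Appl. Math.} 56 (1998).

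\bibitem{DKS} G.~Dziuk, E.~Kuwert, R.~Sch\"atzle. Evolution of elastic curves in $\R^n$: existence and computation. \emph{SIAM J. Math. Anal.} 33 (2002).

\bibitem{EG} C.~M.~Elliott, H.~Garcke. Existence results for diffusive surface motion laws. \emph{Adv. Math. Sci. Appl.} 7 (1997).

\bibitem{EMS} J.~Escher, U.~F.~Mayer, G.~Simonett. The surface diffusion flow for immersed hypersurfaces. \emph{SIAM J. Math. Anal.} 29 (1998).

\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux, T.~M.~Simon. The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478.

\bibitem{GG} H.~Garcke, M.~G\"o\ss wein. On the surface diffusion flow with triple junctions in higher space dimensions. \emph{Geom. Flows} 5 (2020).

\bibitem{GN} H.~Garcke, A.~Novick-Cohen. A singular limit for a system of degenerate Cahn--Hilliard equations. \emph{Adv. Differential Equations} 5 (2000).

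\bibitem{GI} Y.~Giga, K.~Ito. On pinching of curves moved by surface diffusion. \emph{Commun. Appl. Anal.} 2 (1998).

\bibitem{HL} S.~Hensel, T.~Laux. A new varifold solution concept for mean curvature flow: convergence of the Allen--Cahn equation and weak-strong uniqueness. arXiv:2109.04233.

\bibitem{HL2} S.~Hensel, T.~Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. \emph{Interfaces Free Bound.} 25 (2023).

\bibitem{HS} S.~Hensel, K.~Stinson. Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{KT} L.~Kim, Y.~Tonegawa. On the mean curvature flow of grain boundaries. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{KL} M.~Kroemer, T.~Laux. A uniqueness and stability principle for surface diffusion. arXiv preprint, 2022.

\bibitem{LM} G.~Lawlor, F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166 (1994).

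\bibitem{Ma} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems.} Cambridge University Press, 2012.

\bibitem{Mu} W.~W.~Mullins. Theory of thermal grooving. \emph{J. Appl. Phys.} 28 (1957).

\bibitem{Ro} M.~R\"oger. Existence of weak solutions for the Mullins--Sekerka flow. \emph{SIAM J. Math. Anal.} 37 (2005).

\end{thebibliography}

\end{document}
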